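# The isomorphism problem for Lefschetz fibrations is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each g ≥ 2, no algorithm decides whether two genus-g Lefschetz fibrations over S² are isomorphic, or whether two positive Dehn twist factorizations are Hurwitz equivalent. The bound on g is sharp. The problem is also undecidable for Lefschetz pencils. As a consequence, there is a simply connected closed symplectic 4-manifold that cannot be recognized among symplectic 4-manifolds, up to either symplectomorphism or diffeomorphism. The fibrations are twisted fiber sums.

## 1. Introduction

Ozbagci and Stipsicz [OS] glued two copies of Matsumoto's genus-2 fibration by a varying diffeomorphism of the fiber. The gluing map inserts a chosen relation into the fundamental group, while the genus and the number of singular fibers stay fixed. They used this to construct noncomplex 4-manifolds. We use it to encode the word problem.

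By work of Donaldson and Gompf, the classification of integral symplectic 4-manifolds reduces to that of positive Dehn twist factorizations up to Hurwitz moves and global conjugation. Auroux asked whether this *Hurwitz problem* is decidable [A3]; see [A1] for the surrounding program. We show that it is not.

### Previous results

- Genus-1 fibrations are classified by their number of singular fibers (Kas, Moishezon; see [GS]).
- Genus-2 fibrations with irreducible fibers and transitive monodromy are holomorphic [ST]. Auroux classified fibrations with a section up to stabilization by fiber sums [A2].
- Liberman and Teicher [LT] proved that Hurwitz equivalence is undecidable for factorizations of the full twist in the braid groups Bₙ, n ≥ 5. Their factors are arbitrary braids, so their factorizations do not describe Lefschetz fibrations. Their equivalence does not include global conjugation.
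- Markov proved that the homeomorphism and diffeomorphism problems for 4-manifolds are undecidable; see [FHK]. His method stabilizes by connected sums with S²×S², an operation unavailable in the symplectic category.
- Every finitely presented group is the fundamental group of a symplectic 4-manifold [G1]. This does not settle the smooth or symplectic recognition problem, because one must also identify the manifold when the group happens to be trivial.

### Conventions

All Lefschetz fibrations are relatively minimal, have base S², and have one node in each singular fiber. Let Σ_g¹ be the genus-g surface with one boundary component δ. A *positive factorization* is a tuple of right-handed Dehn twists with a prescribed product. A *Hurwitz move* replaces adjacent entries (p,q) by (pqp⁻¹,p). We write ∼ for the equivalence relation these moves generate.

We use the following standard facts [GS, Ma].

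- A positive factorization of t_δᵏ in Mod(Σ_g¹) defines a closed Lefschetz fibration with a section.
- The fundamental group of its total space is π₁(Σ_g¹) modulo δ and the vanishing cycles.
- Hurwitz equivalent factorizations define isomorphic fibrations.
- Isomorphic fibrations have conjugate monodromy groups in the mapping class group of the closed fiber.

Mapping classes are given to algorithms as words in a fixed generating set.

### New results

Fix a finitely presented group K with unsolvable word problem (Novikov, Boone). The letter w denotes a word in its generators, and ∅ is the empty word.

**Theorem A.** For every g ≥ 2 there are an integer k and an algorithm assigning to each w a positive factorization P_w of t_δᵏ in Mod(Σ_g¹). Its length is independent of w, and the associated fibrations X_w have the following properties.

1. If w = 1 in K, then P_w ∼ P_∅.
2. If w ≠ 1 in K, then X_w and X_∅ are not isomorphic Lefschetz fibrations.
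3. If g ≥ 3, then X_∅ is simply connected, while π₁(X_w) contains K whenever w ≠ 1 in K.

Thus isomorphism with the single fibration X_∅ is undecidable. So is Hurwitz equivalence, with or without global conjugation, on either the bordered or the closed fiber. For each g ≥ 3, diffeomorphism of total spaces is undecidable too. In particular, **the isomorphism problem for genus-g Lefschetz fibrations is decidable exactly when g ≤ 1.**

**Theorem B.** There are a fixed compact surface Σ′ with nonempty boundary and an algorithm assigning to each w a positive factorization of the boundary multitwist of Σ′. It defines a Lefschetz pencil on a closed integral symplectic 4-manifold (M_w,ω_w), with [ω_w] dual to the fiber, and the following hold.

1. If w = 1 in K, the factorization is Hurwitz equivalent to the one for ∅, and (M_w,ω_w) is symplectomorphic to (M_∅,ω_∅).
2. M_∅ is simply connected, while π₁(M_w) contains K whenever w ≠ 1 in K.

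All auxiliary choices below are finite and independent of w. They can therefore be built into the algorithms.

## 2. A family of groups

Let F be the free group on x,y, and let F′ be its commutator subgroup. We need a version of the Adian–Rabin theorem in which [x,y]² = 1. The proof adapts Gordon's amalgam construction, as presented in [Mi].

**Lemma 1.** There are a perfect group Λ = F/⟨⟨r₁,…,r_l⟩⟩ and a computable map w ↦ r_w ∈ F such that:

1. [x,y]² = 1 in Λ;
2. r_w r_∅⁻¹ ∈ F′;
3. Γ_w := Λ/⟨⟨r_w⟩⟩ is trivial if w = 1 in K, and contains K otherwise.

*Proof.* Let k₁,…,kₙ generate K, put N = n+4, and let B = ⟨x⟩ ∗ ⟨s | s²⟩.

We first find elements v₀,…,v_N freely generating a free subgroup of B, such that

v₀ = x,  v₁ = c⁻¹(sx)c for some c ∈ B,  vᵢ is conjugate to x for i ≥ 2.

Realize B as the lattice in PSL₂(ℝ) generated by x: z ↦ z+2 and s: z ↦ −1/z. Both x and sx are parabolic. For a parabolic p, choose an open interval I ⊂ ℝP¹ disjoint from all its translates by nonzero powers of p. Since B is a lattice, for any open interval J some element of B carries the complement of I into J. All nonzero powers of the corresponding conjugate of p then carry the complement of J into J. Ping-pong with N+1 disjoint intervals, followed by a simultaneous conjugation, gives the vᵢ.

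In A = K ∗ ⟨x⟩ ∗ ⟨a⟩ put uᵢ = a⁻ⁱeᵢaⁱ, where

e₀ = e₁ = x,  e₂ = x²,  e₃ = x⁻¹ax,  e_{3+j} = k_j x (1 ≤ j ≤ n),  e_N = [w,x].

Let Λ be the quotient of A ∗ B by the relations uᵢ = vᵢ for 0 ≤ i < N. The relation i = 0 identifies the two copies of x. The group Λ is independent of w. In its abelianization, the relations i = 2, 1, 3 successively kill x, s, a, and the remaining ones kill the k_j. So Λ is perfect.

Put y = ca⁻¹. The relation i = 1 gives yxy⁻¹ = sx, so s = [y,x]. The subgroup ⟨x,y⟩ therefore contains B, then a, and then every k_j. Hence Λ has a finite presentation on x,y, and (1) holds.

Fix words in x,y for the old generators and substitute them into u_N v_N⁻¹ to define r_w. Since w occurs only inside a commutator, (2) holds.

If w = 1 in K, then v_N = 1 in Γ_w, so x = 1. Then Γ_w is cyclic and perfect, hence trivial.

Suppose w ≠ 1 in K, and regard A as (K ∗ ⟨x⟩) ∗ ⟨a⟩. Every nonzero power of every eᵢ has a reduced form beginning and ending with a nontrivial element of the first factor. Thus u₀,…,u_N freely generate a free group. Consequently Γ_w is an amalgamated product of A and B, and contains K. ∎

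Killing s makes the perfect group Λ abelian, hence trivial. Therefore **Λ is generated by finitely many involutions**, namely conjugates of s.

## 3. Producing Hurwitz equivalences

For a tuple P in a group G, let Mon(P) be the subgroup generated by its entries. Let ᶠP be the tuple obtained by conjugating every entry by f. A dot denotes concatenation, which corresponds to fiber sum.

The next lemma is well known; see [A2].

**Lemma 2.** If Q has central product and f ∈ Mon(O), then O·Q ∼ O·ᶠQ.

*Proof.* A block with central product can be moved past any entry without changing either. Also (p)·Q ∼ ᵖQ·(p). So we can move Q next to an entry p of O, conjugate it by p, and move it back. The same applies to every conjugate of Q, and the moves are reversible. ∎

Now suppose we are given

(∗) a tuple P with central product and a homomorphism Φ: F×F → G such that Φ(u,u) ∈ Mon(P) for all u ∈ F.

For r ∈ F, let P[r] be the conjugate of P by Φ(r,1). Define

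O = P·P[r₁]⋯P[r_l],  **P_w = O·P[r_w]·P[r_w].**  (3.1)

The length and product of P_w are independent of w. The use of F×F follows Mihailova's fiber product construction [Mih]; this group is also the source of undecidability in [LT].

**Proposition 3.** If w = 1 in K, then P_w ∼ P_∅. Moreover, Φ(F′×1) ⊂ Mon(P_∅), and Mon(P_w) ⊂ Mon(P_∅) for every w.

*Proof.* Suppose w = 1 in K. Put

M = Mon(O·P[r_w]),  N = {u ∈ F : Φ(u,1) ∈ M}.

By (∗), N is normal in F. For r ∈ {r₁,…,r_l,r_w} and u ∈ F, the group M contains both Φ(rur⁻¹,u) and Φ(u,u). Hence [r,u] ∈ N, so r is central in F/N. These elements r normally generate F, because Γ_w = 1. Thus F/N is abelian, and

Φ(F′×1) ⊂ Mon(O·P[r_w]).

This applies in particular to the empty word. Since r_w r_∅⁻¹ ∈ F′, two applications of Lemma 2 give

O·P[r_w]·P[r_w] ∼ O·P[r_w]·P[r_∅] ∼ O·P[r_∅]·P[r_w] ∼ O·P[r_∅]·P[r_∅].

Finally, for arbitrary w, the block P[r_w] is the conjugate of P[r_∅] by Φ(r_w r_∅⁻¹,1) ∈ Mon(P_∅). This gives the last inclusion. ∎

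It remains to realize (∗) by Dehn twists in such a way that P_w detects whether Γ_w is trivial.

## 4. A relation among half twists

We write T for Dehn twists on surfaces with marked points.

Let D be a disc containing a marked point z and a smaller disc E, with z ∉ E. Let e₁,…,e_q be points of E. The mapping class T_{∂D}T_{∂E}⁻¹ pushes z once around E. Decomposing this loop gives

T_{∂D}T_{∂E}⁻¹ = p₁⋯p_q.  (4.1)

Here pᵢ pushes z around eᵢ along an arc ℓᵢ, and the arcs meet only at z. Thus pᵢ is the positive twist about the boundary of a neighborhood of ℓᵢ. The relation also holds when e_q is replaced by a small disc e fixed pointwise. In that case p_q is the twist around ℓ_q ∪ e multiplied by T_{∂e}⁻¹.

**Lemma 4.** Let C have genus h ≥ 1, one boundary component, and m ≥ 2 marked points. Then

T_{∂C} = T_γ H,

where H is a nonempty product of positive half twists, and γ and ∂C bound an annulus containing exactly two marked points.

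*Proof.* Present C as the double cover of D branched at e₁,…,e_{2h+1}. Let e be a small disc around the last branch point. Put m−2 marked points in the disc over e, and the other two over z.

Lift the pushing isotopies in (4.1). For i ≤ 2h, the lift of pᵢ is a positive half twist. The last push lifts to a positive half turn of the two points over z around the disc over e, with that disc fixed. This is the braid Δ_mΔ_{m−2}⁻¹, where Δ_m is the Garside element and Δ_{m−2} is the Garside element on the middle strands. It is a positive braid.

The square of the left side of (4.1) lifts to T_{∂C}T_γ⁻¹, where γ is the preimage of ∂E. ∎

## 5. Proof of Theorem A for g ≥ 3

We treat two cases together. The second is needed only for Theorem B.

- **Case (a):** h = 1 and m = 2g−3, for any g ≥ 3.
- **Case (b):** h = 2 and m = 4, with g = 5.

### The fiber

Let C be as in Lemma 4. Choose a subsurface S ⊂ C whose complement is a collar containing all but two marked points. Let U ⊂ int S be a disc containing those two.

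Choose a double cover C̃ → C, branched at the marked points and trivial over S∖U. In case (a), C̃ has genus g and one boundary component, and we put Σ = C̃. In case (b), it has genus 5 and two boundary components, and we cap one to obtain Σ. In both cases Σ ≅ Σ_g¹.

Choose an epimorphism π₁(C) → F. In case (a), require the boundary to map to [x,y]. In case (b), require it to map to 1. Composing with the projection from C̃ and with F → Λ gives a homomorphism

θ: π₁(Σ) → Λ.

It is onto, because the cover is trivial over S∖U. It kills δ; in case (a) this is Lemma 1(1).

Call a positive factorization of a positive power of t_δ *admissible* if its curves lie in ker θ and are essential in the closed fiber. In case (b), also require them to be nonseparating. Concatenations of admissible factorizations are admissible.

An arc α between two marked points has a simple closed curve α̃ as its preimage. The half twist on α lifts to t_α̃, and θ(α̃) = 1. Since m ≥ 3, the preimage of a second arc crosses α̃ exactly once. So α̃ is nonseparating.

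**Lemma 5.** Every t_α̃ is an entry of an admissible factorization.

*Proof.* The mapping class group of the marked surface C acts transitively on arcs between marked points. After conjugating a relation in C, we may therefore assume that one of its half twists is the one on α. We then lift the relation factor by factor, using the lifts that fix the boundary pointwise.

In case (a), Lemma 4 gives T_{∂C}² = T_γ²H². The curve γ bounds a torus with an odd number of marked points, so its preimage γ̃ is connected. The relation lifts to a factorization of t_δ into t_γ̃ and lifts of half twists. The curve γ̃ splits the closed fiber into pieces of genera g−1 and 1. Its image under θ is conjugate to [x,y]^{±2} = 1.

In case (b), apply Lemma 4 twice. This writes T_{∂C} as T_{γ₀} times positive half twists, where γ₀ bounds a genus-2 subsurface S₀ without marked points.

We can arrange that the cover is nontrivial over S₀. If it is trivial, conjugate the relation by pushing a marked point outside α around a loop that misses α and is nonzero in H₁(C;ℤ/2). This fixes α and changes the class of the cover on S₀ by the dual of that loop.

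The preimages of both sides of γ₀ are now connected. Hence γ₀ lifts to two curves, each nonseparating, and both lie in ker θ. Lifting the relation and capping one boundary component gives the required factorization. ∎

### Sliding a handle

Let b be the core of the annulus over U. It is the preimage of an arc in U. Let a be the preimage of another arc, chosen so that a crosses b once.

Remove the annulus and cap with discs U₊ and U₋. The resulting connected surface Σ_b contains two disjoint copies S₊ ⊃ U₊ and S₋ ⊃ U₋ of S.

Attaching a disc to Σ along b gives a space homotopy equivalent to Σ_b with an arc joining U₊ to U₋. Thus

π₁(Σ)/⟨⟨b⟩⟩ = π₁(Σ_b) ∗ ⟨η⟩,  (5.1)

where η runs once along that arc. Choose the paths from the base point to U_± so that η is freely homotopic to a. Then θ factors through (5.1) and kills η. Using the path to U₊, regard loops in S = S₊ as elements of π₁(Σ_b). The resulting map θ: π₁(S) → Λ is onto.

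Sliding U₊ around a loop of Σ_b that misses U₋ gives a mapping class of Σ fixing b. With the appropriate direction convention, a slide along u ∈ π₁(Σ_b) induces on (5.1) the automorphism

L_u = identity on π₁(Σ_b),  L_u(η) = u⁻¹η.

The map u ↦ L_u is a homomorphism.

**Lemma 6.** There is an admissible factorization whose curves normally generate ker θ.

*Proof.* Since Λ is finitely presented, the kernel of π₁(Σ_b) → Λ is normally generated by finitely many elements uᵢ. Choose a slide fᵢ along each. As θL_{uᵢ} = θ, conjugation by fᵢ preserves admissibility.

By Lemma 5, each of a, b and fᵢ(a) therefore occurs in an admissible factorization. In (5.1), the curves a and fᵢ(a) represent the conjugacy classes of η and uᵢ⁻¹η. Together with b, they normally generate ker θ. Concatenate these factorizations. ∎

### Construction of Φ and P

Choose slides of U along a free basis of π₁(S). They define a homomorphism

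μ: π₁(S) → Mod(S∖int U).

Its copies μ₊ and μ₋ on the two sheets have disjoint supports in Σ. The class μ₊(u) induces L_u, and μ₊(u)μ₋(u) is the lift of μ(u).

Since Λ is perfect, the commutator subgroup of π₁(S) maps onto Λ. Choose a homomorphism

j: F → [π₁(S),π₁(S)]

such that θj is the quotient map F → Λ. Define

Φ(u,v) = μ₊(j(u)) μ₋(j(v)).

Viewed on the marked surface S, the classes μ(u) belong to the two-strand surface braid group B₂(S). The quotient of B₂(S) by the normal closure of a half twist is abelian. Indeed, filling in the diagonal of the configuration space identifies this quotient with π₁(Sym²S) = H₁(S).

Consequently μ(j(x)) and μ(j(y)) are products of half twists and their inverses. Their lifts Φ(x,x) and Φ(y,y) lie in a group generated by finitely many twists t_α̃.

By Lemmas 5 and 6, there is an admissible P that contains all these twists and whose curves normally generate ker θ. Then (∗) holds. Define P_w by (3.1). Proposition 3 proves Theorem A(1).

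### The fundamental group

The curves of P normally generate ker θ. Those of P[r] normally generate Φ(r,1)_*(ker θ).

We claim that the image of the latter subgroup in Λ is ⟨⟨r⟩⟩. It is contained in ⟨⟨r⟩⟩ because θL_{j(r)} and θ agree modulo r. It contains r because

θ(η) = 1  and  θ(L_{j(r)}η) = r⁻¹.

It follows that

π₁(Σ)/⟨⟨curves of P_w⟩⟩ = Γ_w.  (5.2)

The element δ is already trivial in this quotient, so π₁(X_w) = Γ_w. Lemma 1 now gives parts (2) and (3) of Theorem A. ∎

In case (b), all curves of every P_w are nonseparating.

## 6. Proof of Theorem A for g = 2

Here we use twisted sums of Matsumoto's fibration, as in [OS]. We detect Γ_w in the monodromy group.

### Matsumoto's relation

Take (4.1) with q = 3, with D the unit disc, and with z = 0. Lift it under ζ ↦ ζ². The disc E has two preimages E₊ and E₋, containing marked points eᵢ⁺ and eᵢ⁻ respectively.

Let T_± be the twists about ∂E_±. The push pᵢ lifts to the half twist hᵢ on the preimage of ℓᵢ. Put β = h₁h₂h₃. In the braid group B₆ we obtain

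R = βT₊T₋,

where R is rotation by π away from a boundary collar and R² is the full twist. Thus β exchanges E₊ and E₋. Since R commutes with T₊T₋, the tuple

Q = (h₁,h₂,h₃,h₁,h₂,h₃,T₊²,T₋²)

has central product R².

Take the double cover branched at the six points and cap one boundary component. This gives a homomorphism B₆ → Mod(Σ₂¹). It sends R² to t_δ and each entry of Q to a single positive Dehn twist, essential in the closed fiber. The image of Q is a form of Matsumoto's relation [Ma].

We will realize (∗) in B₆. The natural map B₆ → Mod(S²,6) factors through the mapping class group of the closed genus-2 surface, by the Birman–Hilden theorem [FM]. So it suffices to distinguish the monodromy groups up to conjugacy in Mod(S²,6).

### A homomorphism on a finite-index subgroup

Let c ∈ π₁(ℂ∖{e₁,e₂}) be the class of ∂E, and let d be a meridian of e₁ such that c,d form a basis. Put

Ω = ⟨d,c | c²⟩,  W = S²∖{e₁^±,e₂^±}.

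The squaring map sends a loop around ∞ to a conjugate of c^{±2}. It therefore induces a homomorphism π₁(W) → Ω, which is already onto on π₁(E₊∩W). Let W̃ → W be the associated connected regular cover.

Let 𝒢 ⊂ Mod(S²,6) consist of the classes that preserve {e₃⁺,e₃⁻} and lift to an Ω-equivariant homeomorphism of W̃. Such a lift is unique because Ω has trivial center. Its action on the two fibers over e₃^± defines a homomorphism

ρ: 𝒢 → Ω ≀ ℤ/2 = (Ω×Ω) ⋊ ⟨τ⟩.

Here τ exchanges the factors, and we identify the two fibers by transport along the arc of h₃.

Let Π ⊂ B₆ be the group obtained by pushing e₃⁺ inside E₊∖{e₁⁺,e₂⁺}.

**Lemma 7.** The subgroup 𝒢 has finite index. It contains the images of Π and of the entries of Q, and

ρ(h₁) = ρ(h₂) = ρ(T_±²) = 1,  ρ(h₃) = τ,  ρ(Π) = Ω×1.

*Proof.* For i = 1,2, the half twist hᵢ is supported in a twice-punctured disc missing e₃^±. On this disc the covering homomorphism factors through ℤ and sends both meridians to the same generator. The half twist preserves it. So hᵢ has an equivariant lift equal to the identity over the complement of the disc, and ρ(hᵢ) = 1.

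The cover is trivial over a disc supporting h₃. Lifting sheet by sheet gives ρ(h₃) = τ.

Each component over an annular neighborhood of ∂E_± is a double cover of it. Hence T_±² lifts to the simultaneous twist in these annuli. This lift fixes the fibers over e₃^±.

For an element of Π, lift its pushing isotopy. The lift acts by path lifting on the fiber over e₃⁺ and fixes the other fiber. Since π₁(E₊∩W) → Ω is onto, ρ(Π) = Ω×1.

For a class preserving {e₃^±}, membership in 𝒢 depends only on its image in Mod(S²,4). It remains to show that h₁,h₂ generate a finite-index subgroup there.

The torus double cover gives a map Mod(S²,4) → PSL₂(ℤ) with finite kernel [FM]. The arcs of h₁ and h₂ cross once, so their preimages on the torus have algebraic intersection ±2. In a suitable basis their classes are (1,0) and (1,2). The corresponding transvections generate the same subgroup of PSL₂(ℤ) as

$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \begin{pmatrix}1&0\\4&1\end{pmatrix}.$$

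This is the image of the congruence subgroup Γ₀(4), which has finite index. ∎

### Construction of Φ and P

Choose involutions s₁,…,sₙ generating Λ. The kernel of the map Ω → ℤ/n given by d ↦ 1, c ↦ 0 is

Ω₀ = ⟨dⁿ⟩ ∗ ⟨c₁⟩ ∗ ⋯ ∗ ⟨cₙ⟩,  where cᵢ = d^{i−1}cd^{1−i}.

Map Ω₀ onto Λ by dⁿ ↦ 1 and cᵢ ↦ sᵢ. The subgroup 𝒢₀ = ρ⁻¹(Ω₀ ≀ ℤ/2) has finite index in Mod(S²,6). For every w we obtain a homomorphism

ρ_w: 𝒢₀ → Γ_w ≀ ℤ/2.

Choose zᵢ ∈ Π with ρ(zᵢ) = (cᵢ,1). Let P be the concatenation of Q and its conjugates by z₁,…,zₙ. Put zᵢ′ = βzᵢ⁻¹β⁻¹. These elements are supported in E₋, so they commute with all the z_j. Also

zᵢzᵢ′ = (zᵢβzᵢ⁻¹)β⁻¹ ∈ Mon(P).

Choose words ξ_x and ξ_y in s₁,…,sₙ representing x and y in Λ. For u ∈ {x,y}, define

Φ(u,1) = ξ_u(z₁,…,zₙ),  Φ(1,u) = ξ_u(z₁′,…,zₙ′).

This defines a homomorphism F×F → B₆. For u ∈ {x,y},

Φ(u,u) = ξ_u(z₁z₁′,…,zₙzₙ′) ∈ Mon(P),

so (∗) holds. Define P_w by (3.1) and pass to Mod(Σ₂¹). Proposition 3 proves Theorem A(1).

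### Distinguishing the fibrations

Let G_w ⊂ 𝒢₀ be the image of Mon(P_w). Put

D_w = {(γ,γ) : γ ∈ Γ_w} × ⟨τ⟩.

Under ρ_w, each entry of P maps to 1, τ or (sᵢ,sᵢ)τ. Furthermore, ρ_w(Φ(u,1)) = (u,1) for all u ∈ F. So every conjugating element in (3.1) has trivial image, and

ρ_w(G_w) ⊂ D_w.  (6.1)

On the other hand, G_∅ contains the images of h₃ and Φ(F′×1). Since Γ_w is perfect,

ρ_w(G_∅) ⊃ Γ_w×Γ_w.  (6.2)

Suppose X_w and X_∅ are isomorphic. Then ψG_∅ψ⁻¹ = G_w for some ψ ∈ Mod(S²,6). Proposition 3 gives G_w ⊂ G_∅, so

ψᴺG_∅ψ⁻ᴺ ⊂ G_w for every N ≥ 1.

Choose N with ψᴺ ∈ 𝒢₀ and apply ρ_w. The subgroup Γ_w×Γ_w is normal in the wreath product. Hence (6.1) and (6.2) imply Γ_w×Γ_w ⊂ D_w. This forces Γ_w = 1, so w = 1 in K. Theorem A is proved. ∎

## 7. Proof of Theorem B

We complete all the factorizations P_w to pencils by appending one fixed tuple.

**Lemma 8.** Let g,k ≥ 2, and let C be a smooth projective curve of genus g. There are an embedding Σ_g¹ ⊂ int Σ′ and a tuple V of positive Dehn twists on Σ′ with the following properties.

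1. The product of t_δᵏ and the entries of V is the boundary multitwist of Σ′.
2. The group π₁(Σ′)/⟨⟨∂Σ′, δ, curves of V⟩⟩ is π₁(C), and the inclusion induces an isomorphism from π₁(Σ_g¹)/⟨⟨δ⟩⟩ onto it.
3. Each component of the complement of each curve of V meets ∂Σ′.

*Proof.* Fix p ∈ C, with local coordinate z, and let λ be the coordinate on ℙ¹. Blow up C×ℙ¹ at (p,0). Then blow up k−1 more times, each time where the proper transform σ of {p}×ℙ¹ meets the newest exceptional curve. Call the result Y.

The fiber λ = 0 is a reduced chain E₀ ∪ ⋯ ∪ E_k, with E₀ ≅ C. The function z vanishes to order ν along E_ν. Put Z = E₀ ∪ ⋯ ∪ E_{k−1}.

*A linear system.* Set a = 2g+1 and b = ka+1. Consider the span of the functions

λʲu,  with u ∈ H⁰(C,𝒪(ip)),  0 ≤ i ≤ a,  ki ≤ j ≤ b.

These are sections of 𝒪(aσ+bF_∞), where F_∞ is the fiber λ = ∞.

If u has a pole of exact order i, then λʲu vanishes to order j−iν along E_ν. No function on C has a single simple pole. Thus the system is spanned by 1, λ, and functions vanishing to order at least two along every component of Z.

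We claim that it has no base points, contracts Z to a point o, and embeds Y∖Z in the complement of o.

Over λ ≠ 0, the sections λ^{b−1}u and λᵇu already give an embedding, because ap is very ample. The sections λᵇu also separate this locus from the fiber λ = 0.

Near E_k∖Z, use the coordinates (λ,v), where v = z/λᵏ. Choose u_a and u_{a−1} with poles of exact orders a and a−1. In a local trivialization, the sections

λ^{ka}u_a,  λ^{ka+1}u_a,  λ^{k(a−1)}u_{a−1}

are 1, λ and v, multiplied by units that are constant on E_k. They separate points and tangent vectors along E_k∖Z. The first vanishes on Z, where the section 1 does not vanish. This proves the claim.

*A pencil.* A general hyperplane through o has equation λ + f = 0, with f vanishing doubly along Z. Near Z∖E_k, its divisor is exactly Z.

At E_{k−1}∩E_k, choose coordinates with λ = ξξ′ and Z = {ξ = 0}. The equation becomes ξ(ξ′+ξf₁) = 0, which is a node. By Bertini's theorem, the divisor is therefore Z ∪ R, with R smooth and meeting Z transversely at this one point.

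Now take a general pencil of hyperplanes. Its base points are transverse and lie outside Z. Its member through o has the form just described. Every other singular member has one node, by the usual dual variety argument applied to the embedded smooth surface Y∖Z.

Let Σ′ be a regular member with discs around the base points removed. The member Z ∪ R has k nodes. Their vanishing cycles are parallel and cut off a copy of Σ_g¹ corresponding to E₀. Its monodromy is therefore t_δᵏ.

Let V record the other singular members. The monodromy relation of the pencil is (1). The quotient in (2) is π₁(Y) = π₁(C), and the assertion about Σ_g¹ follows because E₀ projects isomorphically to C. Finally, every curve outside Z has positive degree. So each component of each of the other singular members contains a base point, which proves (3). ∎

Take P_w from case (b) of Section 5, with product t_δᵏ. Apply Lemma 8 with g = 5. Then

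P_w·V

is a positive factorization of the boundary multitwist of Σ′. It defines a Lefschetz pencil on a closed 4-manifold M_w.

The curves of P_w are nonseparating. Together with Lemma 8(3), this shows that every component of every fiber contains a base point. Gompf's theorem [G2] equips such a pencil with a symplectic form ω_w dual to the fiber, canonically up to isotopy. In particular, isomorphic pencils give symplectomorphic manifolds.

If w = 1 in K, then P_w·V ∼ P_∅·V by Proposition 3. This proves Theorem B(1).

The normal closure of the curves of P_w contains δ. Hence Lemma 8(2) and (5.2) give

π₁(M_w) = π₁(Σ_g¹)/⟨⟨curves of P_w⟩⟩ = Γ_w.

Lemma 1 now proves Theorem B(2). ∎

**Remark.** The manifolds M_w with w ≠ 1 are not simply connected. Theorem B makes no claim about the diffeomorphism problem when both inputs are promised to be simply connected.

## References

[A1] D. Auroux, *Some open questions about symplectic 4-manifolds, singular plane curves, and braid group factorizations*, arXiv:math/0410119.

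[A2] D. Auroux, *A stable classification of Lefschetz fibrations*, Geom. Topol. 9 (2005), 203–217.

[A3] D. Auroux, *Mapping class group factorizations and symplectic 4-manifolds: some open problems*, in Problems on Mapping Class Groups and Related Topics, Proc. Sympos. Pure Math. 74, AMS, 2006.

[FHK] S. Friedl, T. Hirsch and M. Kegel, *The unsolvability of the homeomorphism problem*, arXiv:2603.23630.

[FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[G1] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[G2] R. Gompf, *Toward a topological characterization of symplectic manifolds*, J. Symplectic Geom. 2 (2004), 177–206.

[GS] R. Gompf and A. Stipsicz, *4-Manifolds and Kirby Calculus*, AMS, 1999.

[LT] E. Liberman and M. Teicher, *The Hurwitz equivalence problem is undecidable*, arXiv:math/0511153.

[Ma] Y. Matsumoto, *Lefschetz fibrations of genus two: a topological approach*, in Topology and Teichmüller Spaces, World Scientific, 1996, 123–148.

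[Mi] C. F. Miller III, *Decision problems for groups: survey and reflections*, in Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, Springer, 1992.

[Mih] K. A. Mihailova, *The occurrence problem for direct products of groups*, Dokl. Akad. Nauk SSSR 119 (1958), 1103–1105.

[OS] B. Ozbagci and A. Stipsicz, *Noncomplex smooth 4-manifolds with genus-2 Lefschetz fibrations*, Proc. Amer. Math. Soc. 128 (2000), 3125–3128.

[ST] B. Siebert and G. Tian, *On the holomorphicity of genus two Lefschetz fibrations*, Ann. of Math. 161 (2005), 959–1020.
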